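\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\bP}{\overline{P}}
\newcommand{\e}{\epsilon}
\newcommand{\TV}{\mathrm{TV}}
\begin{document}
\title[Ergodicity of Navier--Stokes with highly degenerate noise]{Ergodicity of the 3D stochastic Navier--Stokes equations driven by highly degenerate noise}
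\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the 3D Navier--Stokes equations on the torus with an additive trace class noise whose forced Fourier modes generate $\Z^3$. Three wave vectors suffice. We prove that every Markov solution is strong Feller in the critical space $H^{1/2}$, and converges exponentially fast in total variation to its unique invariant measure. The condition on the modes is sharp for the strong Feller property. The proof also gives the strong Feller property of the 2D equations with four forced modes.
\end{abstract}
\maketitle

\section{Introduction}

The randomly forced Navier--Stokes equations in dimension three have global martingale solutions \cite{FG}, but no uniqueness theorem is available for them. To study ergodicity one first selects a family of solutions with the Markov property. One then asks how this family depends on the initial condition, and how it behaves for large times.

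When the noise acts on every Fourier mode, much is known. Da Prato and Debussche \cite{DPD} constructed a strong Feller ergodic selection; see also \cite{DO,Od}. Flandoli and Romito \cite{FR} obtained Markov solutions for any trace class noise, and proved that all of them are strong Feller if the noise is regular and non-degenerate. For non-degenerate noise, Romito proved exponential mixing under an almost sure energy inequality \cite{R08}, and the strong Feller property in $H^\alpha$ for every $\alpha>\frac12$ \cite{R11}.

Romito and Xu \cite{RX} allowed finitely many modes to be unforced, the others having amplitudes comparable to a fixed power of $|k|$. They proved that every Markov solution is then strong Feller and uniquely ergodic. Albeverio, Debussche and Xu \cite{ADX} proved exponential mixing for noise of this kind through the Kolmogorov equation. Both papers leave open the hypoelliptic case, in which only finitely many modes are forced. In that case ergodicity is known for Galerkin approximations \cite{R04} and for a tamed equation \cite{RZ}. In dimension two it is the theorem of Hairer and Mattingly \cite{HM06,HM08}, who use the asymptotic strong Feller property and Wasserstein distances. These tools compare nearby solutions over long times, and so they do not apply to a selection that may be discontinuous after a singularity. To our knowledge, the strong Feller property with finitely many forced modes was not known even in dimension two.

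In this paper we settle the hypoelliptic case for
\begin{equation}\label{e:NSE}
\dot u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=\dot\eta,\qquad \operatorname{div}u=0,\qquad u(0)=x,
\end{equation}
on the torus $[0,2\pi]^3$. We assume only that the noise has trace class covariance and forces a set of modes generating $\Z^3$. This includes the noises of \cite{RX}. The endpoint $H^{1/2}$, which is left open in \cite{R11}, is also covered.

As in \cite{FR,RX}, weak--strong uniqueness reduces the strong Feller property to a statement on local solutions. We show that two local solutions at distance at most $\exp(-N^{1.9})$ can be coupled so that, with high probability, their distance is halved in a time of order $N^{-1.95}$. Repeating this step makes them meet in finite time. The iteration is modelled on the Lebeau--Robbiano method \cite{LR}. The link between null controllability and the strong Feller property is classical for linear equations; see \cite{LX} for a recent example with one Brownian motion. Our coupling by a finite dimensional change of the noise follows an idea of \cite{Sh15,KNS}.

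The main difficulty is to control the modes $|k|\le N$ at a cost below $\exp(N^{1.9})$. Each use of a Norris-type lemma loses a power, and about $N$ uses would be needed. We use instead oscillating controls in the spirit of Agrachev and Sarychev \cite{AS,Sh06}, arranged so that each stage doubles the wave number. These controls are far too large to be typical for the noise. However, they depend holomorphically on parameters, and an estimate on sublevel sets carries the information from large values of the parameters to typical ones.

The method gives a modulus of continuity that is uniform on bounded sets of $H^{3/4}$, but not the almost Lipschitz bound known for non-degenerate noise \cite{R11}. We also do not claim that different Markov solutions have the same invariant measure.

Section \ref{s:results} contains the setting and the main results. Section \ref{s:local} proves the strong Feller property of the local dynamics from the halving step, which is established in Section \ref{s:malliavin}. The controls are constructed in Section \ref{s:control}, where irreducibility is also proved. The appendix contains the algebra of the modes and the auxiliary estimates.

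\section{Description of the problem and main results}\label{s:results}

\subsection{Setting and notation}

Let $H$ be the space of square integrable, divergence free fields with zero mean, with norm $|\cdot|$, and let $\mathcal P$ be the projection onto $H$. Set
\[
A=-\mathcal P\Delta,\qquad B(u,v)=\mathcal P(u\cdot\nabla)v,\qquad \tB(u,v)=B(u,v)+B(v,u).
\]
The space $V_\alpha=D(A^{\alpha/2})$ has norm $|\cdot|_\alpha$, and $V=V_1$. By scaling we may take $\nu=1$, and \eqref{e:NSE} becomes
\begin{equation}\label{e:abs}
du+[Au+B(u,u)]\,dt=Q\,dW,\qquad u(0)=x,
\end{equation}
with $W$ a cylindrical Wiener process on $H$.

For $k\in\Z^3\setminus\{0\}$, let $H_k$ be the space of the fields $a\cos k\cdot y+a'\sin k\cdot y$ with $a,a'\perp k$. An element $b$ of some $H_k$ is called a \emph{plane wave}; it satisfies $B(b,b)=0$. We write $\pi_N$ for the projection onto the modes $|k|_\infty\le N$, and $\pi_N^\perp=Id-\pi_N$. On complexified spaces, operators and scalar products are extended complex linearly in each argument. Finally, $\|m-m'\|_\TV=\sup_\Gamma|m(\Gamma)-m'(\Gamma)|$.

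\begin{assumption}\label{a:Q}
The operator $Q$ is Hilbert--Schmidt on $H$, and its range contains $H_k$ for all $k$ in a set $\K$ that generates the group $\Z^3$.
\end{assumption}

We may take $\K$ finite and symmetric. Let $F_0=\sum_{k\in\K}H_k$, let $Q^{-1}:F_0\to H$ be a linear right inverse of $Q$, and put $\varsigma=\operatorname{Tr}QQ^*$.

We call $\alpha\ge\frac34$ \emph{admissible} if $Q$ is Hilbert--Schmidt from $H$ to $V_{\alpha'}$ for some $\alpha'>\alpha-1$. We fix an admissible $\alpha$ and write $\W=V_\alpha$. The value $\frac34$ is always admissible. The noises of \cite{RX} satisfy Assumption \ref{a:Q}, and the exponent $2\alpha_0+\frac12$ used there is admissible.

\subsection{Markov solutions}

Let $\xi$ be the canonical process on $C([0,\infty);D(A)')$, with filtration $(\mathcal B_t)$.

\begin{defn}\label{d:sol}
A \emph{martingale solution} starting at $x\in H$ is a probability measure on this space with the following properties.
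\begin{enumerate}
\item Almost surely $\xi_0=x$ and $\xi\in L^\infty_{loc}([0,\infty);H)\cap L^2_{loc}([0,\infty);V)$.
\item For $\phi\in D(A)$, the process $\langle\xi_t-x,\phi\rangle+\int_0^t\langle A\xi_s+B(\xi_s,\xi_s),\phi\rangle\,ds$ is a continuous martingale with quadratic variation $t|Q^*\phi|^2$.
\item The process $\mathcal E_t=|\xi_t|^2+2\int_0^t|\xi_s|_1^2\,ds-\varsigma t$ is integrable. For $s=0$ and for almost every $s>0$, one has $\E[\mathcal E_t|\mathcal B_s]\le\mathcal E_s$ for all $t\ge s$.
\end{enumerate}
A \emph{Markov solution} is a measurable family $(\Pb_x)_{x\in H}$ of martingale solutions such that, for each $x$, the Markov property under $\Pb_x$ holds at all times outside a Lebesgue null set $T_x\subset(0,\infty)$.
\end{defn}

Markov solutions exist for every Hilbert--Schmidt $Q$ \cite{FR}. Put $P_t(x,\cdot)=\Pb_x[\xi_t\in\cdot\,]$. Then $P_{s+t}f(x)=P_sP_tf(x)$ for $s\notin T_x$, $t\ge0$ and bounded Borel $f$. Property (3) and Gronwall's lemma give
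\begin{equation}\label{e:energy}
\E_x|\xi_t|^2\le e^{-2t}|x|^2+\varsigma,\qquad 2\int_0^t\E_x|\xi_s|_1^2\,ds\le|x|^2+\varsigma t.
\end{equation}

\subsection{The local dynamics}

Let $\I g(t)=\int_0^te^{-(t-s)A}g(s)\,ds$ and $z(t)=\int_0^te^{-(t-s)A}Q\,dW_s$. Fix $\gamma=\frac25$. Let $Y_T$ be the space of continuous paths in the complexification of $\W$ for which
\[
\|v\|_T=\sup_{t\le T}|v(t)|_\alpha+\sup_{s<t\le T}\frac{|v(t)-v(s)|_{\alpha-2\gamma}}{(t-s)^\gamma}<\infty .
\]
Note that $\|e^{-\cdot A}x\|_T\le2|x|_\alpha$. For a finite sum $G(t)=\sum_\omega e^{i\omega t}G_\omega$ with $\omega\in\R$, set
\[
[G]=\sum_\omega(1+|\omega|)^{-\gamma}|G_\omega|_{\alpha+2}.
\]
The next lemma and the next theorem are proved in the appendix.

\begin{lem}\label{l:est}
Let $0<T\le1$.
\begin{enumerate}
\item[(a)] $\|\I B(u,v)\|_T\le CT^{1/8}\sup_{[0,T]}|u|_\alpha\sup_{[0,T]}|v|_\alpha$.
\item[(b)] $\|\I G\|_T\le C[G]$ and $\|\I\tB(G,v)\|_T\le C[G]\|v\|_T$.
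\item[(c)] $\Pb[\|z\|_T>\delta]\le C_{p,\delta}T^p$ for all $p,\delta>0$. Moreover $z\in L^4_{loc}([0,\infty);V)$ almost surely.
\end{enumerate}
\end{lem}

Consider the mild equation
\begin{equation}\label{e:mild}
u=\zeta-\I B(u,u),\qquad \zeta=e^{-\cdot A}x+z.
\end{equation}
We recall its local theory, which goes back to \cite{FK}. One has
\begin{equation}\label{e:L4}
\|\I B(u,v)\|_{L^4V}\le C\|u\|_{L^4V}\|v\|_{L^4V},\qquad\|e^{-\cdot A}x\|_{L^4V}\le C|x|_{1/2}.
\end{equation}
So for $x\in V_{1/2}$ there is a unique maximal solution $u(\cdot;x)\in L^4_{loc}([0,\tau_x);V)$, and $\int_0^{\tau_x}|u|_1^4\,dt=\infty$ if $\tau_x<\infty$.

By (a), if $\sup_{[0,T]}|\zeta|_\alpha\le R$ and $T\le T(R)$, there is a unique solution in $C([0,T];\W)$, and $\sup|u-\zeta|_\alpha\le1$. This holds for complex $\zeta$ too. The solution is holomorphic in $\zeta$, with derivative $Id+O_R(T^{1/8})$. It belongs to $L^4V$ by maximal regularity, because $B(u,u)\in L^\infty V_{-1}$. Thus for $x\in\W$ the lifetime $\tau'_x$ of the solution in $\W$ satisfies $\tau_x'\le\tau_x$. The formula
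\[
\bP_tf(x)=\E[f(u(t;x));\,t<\tau'_x]
\]
defines a sub-Markov semigroup on $\W$, which does not depend on any selection.

\begin{thm}[Weak--strong uniqueness]\label{t:ws}
Let $x\in V_{1/2}$. Under any martingale solution starting at $x$, and for every $t$, the law of $\xi_t$ dominates the measure $\Pb[u(t;x)\in\cdot\,,\ t<\tau_x]$. In particular $P_t(x,\cdot)\ge\bP_t(x,\cdot)$ for $x\in\W$.
\end{thm}

\subsection{Main results}

\begin{thm}\label{t:sf}
Under Assumption \ref{a:Q}, let $(\Pb_x)_{x\in H}$ be any Markov solution.
\begin{enumerate}
\item For all $R,t_0,\e>0$ there is $r>0$, independent of the Markov solution, such that $\|P_t(x,\cdot)-P_t(y,\cdot)\|_\TV\le\e$ whenever $t\ge t_0$, $|x|_\alpha\le R$ and $|x-y|_\alpha\le r$.
\item For every $t>0$, the map $x\mapsto P_t(x,\cdot)$ is continuous in total variation on $V_{1/2}$. In particular $P_t$ is strong Feller in $V_\beta$ for every $\beta\ge\frac12$.
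\end{enumerate}
\end{thm}
\begin{proof}
(1) Take $s$ and $r\le1$ from Theorem \ref{t:local} below, with $s$ so small that $2s<t_0$ and $\Pb[\tau_x'\le2s]\le\e$ for $|x|_\alpha\le R+1$. Choose $s'\in[s,2s]\setminus(T_x\cup T_y)$. For $0\le f\le1$ put $f'=P_{t-s'}f$. By Theorem \ref{t:ws},
\[
P_tf(x)=P_{s'}f'(x)\le\bP_{s'}f'(x)+\e\le\bP_{s'}f'(y)+2\e\le P_tf(y)+2\e .
\]
This proves (1), since $\e$ is arbitrary and $f$ may be replaced by $1-f$.

(2) Let $x_n\to x$ in $V_{1/2}$ and $s<t/2$. Let $\mathcal N$ be the event $\|e^{-\cdot A}x+z\|_{L^4(0,s;V)}\le\delta$, where $\delta$ is a small absolute constant. Then $\Pb[\mathcal N]\to1$ as $s\to0$. By \eqref{e:L4}, on $\mathcal N$ the solutions $u(\cdot;x_n)$ exist on $[0,s]$ for large $n$, and converge to $u(\cdot;x)$ in $L^4(0,s;V)$. Average the Markov property over $s'\in(0,s)$ and use Theorem \ref{t:ws}. For $0\le f\le1$, and for $y=x$ or $y=x_n$, we get
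\[
\Bigl|P_tf(y)-\E\Bigl[1_{\mathcal N}\,\frac1s\int_0^sP_{t-s'}f(u(s';y))\,ds'\Bigr]\Bigr|\le\Pb[\mathcal N^c].
\]
By (1) with $\alpha=\frac34$, the functions $P_{t-s'}f$ are equicontinuous on $V$. Hence $\limsup_n\|P_t(x_n,\cdot)-P_t(x,\cdot)\|_\TV\le2\Pb[\mathcal N^c]$. Let $s\to0$.
\end{proof}

\begin{thm}\label{t:ergodic}
Under Assumption \ref{a:Q}, every Markov solution has a unique invariant probability measure $\mu$. There are $C,c>0$, depending only on $Q$, such that
\[
\|P_t(x,\cdot)-\mu\|_\TV\le C(1+|x|^2)e^{-ct}\qquad\text{for all }x\in H,\ t\ge0 .
\]
For every admissible $\alpha$, one has $\mu(V_\alpha)=1$, and $\mu$ charges every non-empty open subset of $V_\alpha$.
\end{thm}
\begin{proof}
Take first $\alpha=\frac34$. By Theorem \ref{t:sf} there is a ball $\mathcal O\subset\W$ such that $\|P_t(x,\cdot)-P_t(y,\cdot)\|_\TV\le\frac12$ for $x,y\in\mathcal O$ and $t\ge1$.

Let $|x|^2\le8\varsigma$. By \eqref{e:energy} there is $s\in(0,1)\setminus T_x$ such that $P_s(x,\cdot)$ gives mass at least $\frac12$ to a fixed ball of $V$. This ball is compact in $\W$. By Proposition \ref{p:support}, $P_{s'}(x,\mathcal O)$ is therefore bounded below, uniformly in $x$ and $s'\in[2,3]$. Choosing $s'\notin T_x\cup T_y$, we find $c_0\in(0,1)$ such that
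\[
\|P_t(x,\cdot)-P_t(y,\cdot)\|_\TV\le1-c_0\qquad\text{if }|x|^2+|y|^2\le8\varsigma,\ t\in[4,5].
\]

We now follow the proof of Harris' theorem in \cite{HM11}. Let $\beta=c_0/(2\varsigma)$ and $\|m\|_\beta=\int(1+\beta|x|^2)\,d|m|$. For $t\in[4,5]$ and $v=|x|^2+|y|^2$, \eqref{e:energy} gives
\[
\|(\delta_x-\delta_y)P_t\|_\beta\le
\begin{cases}2-c_0+\frac12\beta v&\text{if }v\le8\varsigma,\\ 2+\frac34\beta v&\text{if }v>8\varsigma.\end{cases}
\]
In both cases this is at most $\kappa(2+\beta v)$, with a fixed $\kappa<1$. Integrating against the positive and negative parts of $m-m'$, we get $\|(m-m')P_t\|_\beta\le\kappa\|m-m'\|_\beta$ for probability measures $m,m'$.

Fix $x,y\in H$ and $s\ge0$, and let $D(t)=\|P_t(x,\cdot)-P_{t+s}(y,\cdot)\|_\beta$. Then $D\le C(1+|x|^2+|y|^2)$. For almost every $t'$ and all $t\in[4,5]$ we have $D(t'+t)\le\kappa D(t')$. So $D(t)\le C(1+|x|^2+|y|^2)e^{-ct}$ for every $t$. Thus $P_t(x,\cdot)$ converges at the stated rate to a limit $\mu$ independent of $x$. Letting $s\to\infty$ outside $T_x$ in $P_{s+t}f(x)=P_sP_tf(x)$ shows that $\mu$ is invariant. Uniqueness follows by dominated convergence.

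Since $P_t(x,V)=1$ for almost every $t$, we have $\mu(V)=1$. Now let $\alpha$ be any admissible exponent. A solution of \eqref{e:mild} that is continuous in $V_\beta$, with $\frac34\le\beta<\alpha$, is continuous in $V_{(\beta+1/8)\wedge\alpha}$ at later times, by \eqref{e:B} below. Iterating this and using Theorem \ref{t:ws}, we get $P_t(x,V_\alpha)\to1$ as $t\to0$, for each $x\in V$. Invariance gives $\mu(V_\alpha)=1$. The last claim follows from invariance and Proposition \ref{p:support}.
\end{proof}

The next result shows that the condition on the modes is sharp. If each $H_k$ is either contained in the range of $Q$ or orthogonal to it, then the strong Feller property holds if and only if the forced modes generate $\Z^3$.

\begin{prop}
Let $\Lambda$ be a proper subgroup of $\Z^3$, and let $H_\Lambda$ be the closed span of the $H_k$ with $k\in\Lambda$. If $Q$ is Hilbert--Schmidt with range in $H_\Lambda$, then no Markov solution is strong Feller in any $V_\beta$.
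\end{prop}
\begin{proof}
Take $\alpha=\frac34$, and $b\in H_k$ with $k\notin\Lambda$ and $|b|_\alpha=1$. On the event $\|z\|_t\le1$, for small $t$ and $0<s\le1$,
\[
u(t;0)\in H_\Lambda,\qquad|u(t;sb)-u(t;0)-se^{-tA}b|_\alpha\le Ct^{1/8}s .
\]
Hence $u(t;sb)\notin H_\Lambda$. By Theorem \ref{t:ws}, for small $t$ we have $P_t(0,H_\Lambda)\ge\frac34$, while $P_t(sb,H_\Lambda)\le\frac14$ for all $s\in(0,1]$.
\end{proof}

\begin{thm}\label{t:2d}
Consider \eqref{e:abs} on the two dimensional torus. Let Assumption \ref{a:Q} hold with $\Z^2$ in place of $\Z^3$, and let $\K$ contain two vectors of different lengths. Then the transition semigroup is strong Feller in $H$, and the conclusions of Theorem \ref{t:ergodic} hold.
\end{thm}

The condition on $\K$ is that of \cite{HM06}. An example is $\K=\{\pm(1,0),\pm(1,1)\}$.

\begin{proof}
The dimension enters our proofs in three ways. The bounds on $B$ and on the number of modes remain true in dimension two. Lemmas \ref{l:sat} and \ref{l:split} are proved in both dimensions. Finally, in the proof of Theorem \ref{t:sf}(2) we can now use the pathwise continuity of $x\mapsto u(\cdot;x)$ from $H$ to $L^2(0,s;V)$, and take for $\mathcal N$ the whole space.
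\end{proof}

\section{Strong Feller property of the local dynamics}\label{s:local}

\begin{thm}\label{t:local}
For all $R,\e,s_0>0$ there are $s\in(0,s_0)$ and $r>0$ such that
\[
\bP_tf(x)\le\bP_tf(y)+\e
\]
for all $t\ge s$, all Borel $f:\W\to[0,1]$, and all $x,y$ with $|x|_\alpha\le R$ and $|x-y|_\alpha\le r$.
\end{thm}

From now on $N$ is a large real parameter, and
\[
t_N=\exp(-\log^2N),\qquad T_N=t_N+N^{-1.95}.
\]
We write $X\lesssim Y$ if $X\le N^CY$ for large $N$, with $C$ depending only on $R$, $\alpha$ and $Q$. Note that every positive power of $t_N$ decays faster than every power of $N$.

The theorem rests on the following halving step, which is proved in Section \ref{s:malliavin}.

\begin{lem}\label{l:step}
Fix $R$ and let $N$ be large. Let $r\le\exp(-N^{1.9})$ and $\beta\ge0$. Let $f,f':\W\to[0,1]$ be Borel functions such that $f(x)\le f'(y)+\beta$ whenever $|x-y|_\alpha\le r/2$. Then
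\[
\bP_{T_N}f(x)\le\bP_{T_N}f'(y)+\beta+N^{-4}\qquad\text{whenever }|x|_\alpha\le R,\ |x-y|_\alpha\le r .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $N_j=j^{0.52}$. The series $\sum T_{N_j}$ and $\sum N_j^{-4}$ converge, because $0.52\cdot1.95>1$. Also $2^{-j}\le\exp(-N_j^{1.9})$ for large $j$, because $0.52\cdot1.9<1$. For $j_0$ large, put
\[
s=\sum_{j\ge j_0}T_{N_j},\qquad\delta=\sum_{j\ge j_0}N_j^{-4},\qquad r=2^{-j_0},\qquad\mathcal N=\{\|z\|_s\le1\}.
\]
On $\mathcal N$, the solutions from $x$ and $y$ are continuous in $\W$ on $[0,s]$, and $|u(\cdot;x)|_\alpha\le R+2$.

Let $f:\W\to[0,1]$ be Lipschitz, and let $J>j_0$. Set $f_J=f_J'=f$, and for $j_0\le j<J$ define
\[
f_j=1_{\{|\cdot|_\alpha\le R+2\}}\bP_{T_{N_j}}f_{j+1},\qquad f'_j=\bP_{T_{N_j}}f'_{j+1}.
\]
Lemma \ref{l:step}, with radius $R+2$, and backward induction give
\[
f_j(x')\le f_j'(y')+2^{-J}\operatorname{Lip}(f)+\sum_{i=j}^{J-1}N_i^{-4}\qquad\text{whenever }|x'-y'|_\alpha\le2^{-j}.
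\]
Take $j=j_0$ and $s_J=\sum_{j_0\le j<J}T_{N_j}$. We obtain
\[
\E[f(u(s_J;x));\mathcal N]\le\E[f(u(s_J;y));\mathcal N]+\Pb[\mathcal N^c]+2^{-J}\operatorname{Lip}(f)+\delta .
\]
Letting $J\to\infty$ gives $\bP_sf(x)\le\bP_sf(y)+2\Pb[\mathcal N^c]+\delta$. This inequality extends to all Borel $f:\W\to[0,1]$ by regularity of measures, and to later times by the semigroup property. Finally $s$, $\delta$ and $\Pb[\mathcal N^c]$ tend to $0$ as $j_0\to\infty$.
\end{proof}

\section{The Malliavin matrix and proof of Lemma \ref{l:step}}\label{s:malliavin}

We perturb the noise by the following family of controls, which is constructed in Section \ref{s:control}. The path $z$ is treated here as a given function.

\begin{lem}\label{l:control}
Fix $R$ and let $N$ be large. Let $(b_i)_{i\in I}$ be plane waves in $\pi_NH$, with $\#I\le N^{18}$ and $\sum_i|b_i|_\alpha\le R$. There are an integer $2\le n\le CN$ and continuous controls $g_\lambda:[0,t_N]\to F_0\otimes\C$, polynomial in $\lambda\in\C^I$ and real for real $\lambda$, with the following properties.
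\begin{enumerate}
\item $\sup_t|g_\lambda(t)|\le|\lambda|_\infty\exp(N^{0.88})$ for $|\lambda|_\infty\le1$.
\item If $\|z\|_{t_N}\le1$, the equation $u=e^{-\cdot A}x+z+\I g_\lambda-\I B(u,u)$ has a solution in $Y_{t_N}$ for all complex $x,\lambda$ with $|x|_\alpha<R$ and $|\lambda|_\infty<1+\frac1n$. This solution is holomorphic in $(x,\lambda)$, and
\[
\Bigl|u(t_N)-e^{-t_NA}x-z(t_N)-\sum_i\lambda_i^nb_i\Bigr|_\alpha\le t_N^{1/9}.
\]
\end{enumerate}
\end{lem}

\subsection{Proof of Lemma \ref{l:step}}

In this section scalar products, adjoints and operator norms are those of $\W$. Let $e_1,\dots,e_d$ be an orthonormal basis of $\pi_N\W$ made of plane waves. Put
\begin{gather*}
m=\lceil N^{14}\rceil,\qquad I=\{1,\dots,d\}\times\{1,\dots,m\},\qquad b_{(p,q)}=e_p/\#I,\\
\sigma=\exp(-2N^{0.88}),\qquad\e=\exp(-N^{1.89}).
\end{gather*}
Apply Lemma \ref{l:control} with radius $R+2$, and extend $g_\lambda$ by zero to $[0,T_N]$. For $\|z\|_{T_N}\le1$, let $\Phi(x,\lambda)$ and $S(x,\lambda)$ be the values of the controlled solution at times $t_N$ and $T_N$. Both maps are holomorphic, and bounded by a constant $C_R$, on the domain of Lemma \ref{l:control}(2). For $|x|_\alpha\le R$ and $|\lambda|_\infty\le1$, Cauchy's estimates give
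\begin{equation}\label{e:dPhi}
\|D_x\Phi\|\le2,\qquad|\partial_{\lambda_i}\Phi-n\lambda_i^{n-1}b_i|_\alpha\le nt_N^{1/9},\qquad|\partial_{\lambda_i}\Phi|_\alpha\le1 .
\end{equation}

Let $\rho$ be the uniform probability measure on $[-\sigma,\sigma]^I$. The derivative $D_\lambda S$ is the Malliavin derivative along our family of controls. The next lemma expresses its non-degeneracy.

\begin{lem}\label{l:inverse}
Fix real $x$ and $z$ with $|x|_\alpha\le R$ and $\|z\|_{T_N}\le1$. There is a set $\mathcal G$ with $\rho(\mathcal G)\ge1-N^{-5}$ such that, for $\lambda\in\mathcal G$ and $h\in\W$, some $\eta\in\R^I$ satisfies
\[
|\eta|_{\ell^1}\le8\e^{-1}|h|_\alpha,\qquad|D_xS(x,\lambda)h+D_\lambda S(x,\lambda)\eta|_\alpha\le\tfrac15|h|_\alpha .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:step}]
Let $\lambda\in[-\sigma,\sigma]^I$. By the Cameron--Martin theorem, the laws of $z+\I g_\lambda$ and $z$ are at total variation distance at most $\|Q^{-1}g_\lambda\|_{L^2H}\le C\exp(-N^{0.88})$. Together with Lemma \ref{l:est}(c), this gives
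\begin{equation}\label{e:CM}
\Bigl|\bP_{T_N}f(x)-\E\Bigl[1_{\{\|z\|_{T_N}\le1\}}\int f(S(x,\lambda))\,\rho(d\lambda)\Bigr]\Bigr|\le N^{-5}.
\end{equation}
The same bound holds for $f'$ and $y$.

Fix $z$ with $\|z\|_{T_N}\le1$. Divide $[-\sigma,\sigma]^I$ into equal cubes with side between $\e^2$ and $2\e^2$. In each cube $\mathcal Q$ that meets $\mathcal G$, choose $\lambda_0\in\mathcal Q\cap\mathcal G$, and let $\eta$ be given by Lemma \ref{l:inverse} at $\lambda_0$ with $h=y-x$. Since $r\le\e^4$, we have $|\eta|_{\ell^1}\le8r/\e\le8\e^3$.

By Cauchy's estimates, the second derivative of $S$ near $(x,\lambda_0)$ is bounded by $C_R$ for the norm $\max(|\cdot|_\alpha,|\cdot|_\infty)$. So for all $\lambda\in\mathcal Q$,
\[
|S(y,\lambda+\eta)-S(x,\lambda)|_\alpha\le\frac r5+C_R\,\e^2\,\frac r\e\le\frac r2 .
\]
The fraction of points $\lambda\in\mathcal Q$ with $\lambda+\eta\notin\mathcal Q$ is at most $|\eta|_{\ell^1}/\e^2\le8\e$. Therefore
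\[
\int_{\mathcal Q}f(S(x,\lambda))\,d\rho\le\int_{\mathcal Q}f'(S(y,\lambda))\,d\rho+(\beta+8\e)\rho(\mathcal Q).
\]
The cubes that miss $\mathcal G$ have total mass at most $N^{-5}$. Sum over the cubes, integrate in $z$, and use \eqref{e:CM}. The total error is at most $\beta+3N^{-5}+8\e\le\beta+N^{-4}$.
\end{proof}

\subsection{Sublevel sets of holomorphic maps}

The next lemma is a quantitative counterpart, for one model map, of the semicontinuity of singularity exponents \cite{DK}. What matters is that the bound decays exponentially in $m$. The proof uses an auxiliary polynomial, as in transcendence theory.

\begin{lem}\label{l:sublevel}
Let $m,n\ge1$. Let $G_1,\dots,G_m$ be holomorphic on the unit polydisc of $\C^m$, with $|G_i(\lambda)-\lambda_i^n|\le1/(2\sqrt m)$. Then for all $\delta>0$,
\[
\operatorname{Leb}\bigl\{\lambda\in[-\tfrac12,\tfrac12]^m:\max_i|G_i(\lambda)|\le\delta\bigr\}\le\bigl(C(\sqrt m\,\delta)^{1/(8n)}\bigr)^m,
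\]
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
Let $\mathcal H$ be the Hardy space of the polydisc, in which the monomials are orthonormal. Let $\mathcal H_0$ be the span of the $n^m$ monomials whose exponents are all less than $n$. Assign every other monomial to the first index $i$ whose exponent is at least $n$. This gives a linear decomposition
\[
f=f_0+\sum_i\lambda_i^nf_i,\qquad f_0\in\mathcal H_0,\qquad\|f\|^2=\|f_0\|^2+\sum_i\|f_i\|^2 .
\]
The operator $f\mapsto f_0+\sum_iG_if_i$ is within $\frac12$ of the identity, so its inverse has norm at most $2$. Hence there are linear maps $\mathcal R:\mathcal H\to\mathcal H_0$ and $\mathcal D_i:\mathcal H\to\mathcal H$ with
\[
f=\mathcal Rf+\sum_iG_i\mathcal D_if,\qquad\sum_i\|\mathcal D_if\|\le2\sqrt m\,\|f\| .
\]
Iterating $m$ times, we get
\[
f=\sum_{|\beta|<m}G^\beta\mathcal R_\beta f+\sum_{i_1,\dots,i_m}G_{i_1}\cdots G_{i_m}\mathcal D_{i_m}\cdots\mathcal D_{i_1}f,
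\]
with linear maps $\mathcal R_\beta:\mathcal H\to\mathcal H_0$.

There are $\binom{2m-1}{m}<4^m$ multi-indices $\beta$. The polynomials of degree less than $q=4n$ in each variable form a space of dimension $4^mn^m$. So one of them satisfies $\|f\|=1$ and $\mathcal R_\beta f=0$ for all $\beta$. Evaluation at a point of $[-\frac12,\frac12]^m$ has norm at most $(4/3)^{m/2}$ on $\mathcal H$. It follows that $|f|\le(3\sqrt m\,\delta)^m$ on the sublevel set.

Let $p=c\prod_j(s-s_j)$ be a polynomial in one variable of degree less than $q$. Its coefficients are bounded by $|c|\prod_j(1+|s_j|)$, and $\int_{-1/2}^{1/2}|s-s_j|^{-1/2}ds\le C(1+|s_j|)^{-1/2}$. By H\"older's inequality,
\[
\int_{-1/2}^{1/2}|p|^{-1/(2q)}\,ds\le C|a|^{-1/(2q)}\qquad\text{for every coefficient }a\text{ of }p .
\]
Some coefficient of $f$ has modulus at least $q^{-m/2}$. Applying the last bound in one variable after another gives
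\[
\int_{[-1/2,1/2]^m}|f|^{-1/(2q)}\le C^mq^{m/(4q)}\le(2C)^m.
\]
Markov's inequality concludes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{l:inverse}}

\emph{Step 1: reduction to finitely many dimensions.}
Let $L=\lceil N^2\rceil$ and $M=N^3$. Divide $[t_N,T_N]$ into $L$ equal intervals, and let $\J_1,\dots,\J_L$ be the derivatives of the flow over these intervals, along the controlled solution. They are holomorphic in $\lambda$. With $\J=\J_L\cdots\J_1$ we have $DS=\J D\Phi$.

The derivative of the flow over any subinterval differs from the Stokes semigroup by at most $C_RT_N^{1/8}\le\frac1{100}$. Hence
\begin{equation}\label{e:J}
\|\J_L\cdots\J_{l+1}\|\le2,\qquad\|\J\pi_N^\perp\|\le\tfrac1{20},\qquad\|\J_l\pi_M^\perp\|\le e^{-1}.
\end{equation}
Put $K_0=Id$ and $K_l=\J_l\pi_M^\perp K_{l-1}$. Then $\|K_l\|\le e^{-l}$, and $K_lb_i=0$ for $l\ge1$.

For real $\lambda$ and $|\phi|_\alpha\le1$, let $\phi_l=(\J_L\cdots\J_{l+1})^*\phi$, so that $\phi_0=\J^*\phi$ and $\phi_L=\phi$. Splitting $\phi_l$ into its low and high parts at each step gives
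\begin{equation}\label{e:tel}
\langle\phi,\J v\rangle=\sum_{l=0}^{L-1}\langle\pi_M\phi_l,K_lv\rangle+\langle\phi,K_Lv\rangle\qquad(v\in\W).
\end{equation}
The sequence $(\pi_M\phi_l)_{l<L}$ lies in a product of $L$ balls of radius $2$ in $\pi_M\W$. This product does not depend on $\lambda$, and it has dimension at most $CN^{11}$. Choose in it a net $\Psi$ of precision $e^{-N^2}$ in each component, with $\#\Psi\le\exp(CN^{13})$. For $\psi\in\Psi$ and $i\in I$, define the holomorphic function
\[
G_i^\psi(\lambda)=\sum_{l=0}^{L-1}\langle\psi_l,K_l(\lambda)\,\partial_{\lambda_i}\Phi(x,\lambda)\rangle .
\]
By \eqref{e:dPhi},
\begin{equation}\label{e:G}
|G_i^\psi(\lambda)-n\lambda_i^{n-1}\langle\psi_0,b_i\rangle|\le4nt_N^{1/9}\qquad\text{for }|\lambda|_\infty\le1 .
\end{equation}

\emph{Step 2: the good set.}
Let $\psi\in\Psi$ satisfy $|\pi_N\psi_0|_\alpha\ge\frac1{40}$. For some $p$, the number $a=n\langle\psi_0,e_p\rangle/\#I$ satisfies $|a|\gtrsim1$. Freeze all variables except $\lambda_{(p,1)},\dots,\lambda_{(p,m)}$. By \eqref{e:G}, Lemma \ref{l:sublevel} applies to the functions $G^\psi_{(p,q)}/a$, with exponent $n-1$. Since $n\le CN$, it gives
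\[
\rho\bigl\{\max_i|G_i^\psi|\le\e\bigr\}\le\bigl(C\sigma^{-1}(N^C\e)^{1/(8n)}\bigr)^m\le\bigl(Ce^{2N^{0.88}-cN^{0.89}}\bigr)^m\le e^{-m}.
\]
Let $\mathcal G$ be the complement of the union of these sets over all such $\psi$. Then $\rho(\mathcal G^c)\le\exp(CN^{13}-N^{14})\le N^{-5}$.

\emph{Step 3: duality.}
Let $\lambda\in\mathcal G$ and $|\phi|_\alpha=1$, and suppose $|\pi_N\J^*\phi|_\alpha>\frac1{20}$. Take $\psi\in\Psi$ within $e^{-N^2}$ of $(\pi_M\phi_l)_l$. Then $|\pi_N\psi_0|_\alpha\ge\frac1{40}$. By \eqref{e:tel} and \eqref{e:dPhi},
\[
|\langle\phi,\partial_{\lambda_i}S\rangle-G_i^\psi(\lambda)|\le3e^{-N^2}\le\e/2 .
\]
Hence $|(D_\lambda S)^*\phi|_\infty\ge\e/2$. Since $\|\J\|\le2$, it follows that for all $\phi\in\W$,
\[
|\pi_N\J^*\phi|_\alpha\le\tfrac1{20}|\phi|_\alpha+4\e^{-1}|(D_\lambda S)^*\phi|_\infty .
\]
Combining this with \eqref{e:J} and $\|D_x\Phi\|\le2$, we obtain
\[
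|(D_xS)^*\phi|_\alpha\le\tfrac15|\phi|_\alpha+8\e^{-1}|(D_\lambda S)^*\phi|_\infty .
\]
The right hand side is the support function of the closed convex set
\[
\{v-D_\lambda S\,\eta:\ |v|_\alpha\le\tfrac15,\ |\eta|_{\ell^1}\le8\e^{-1}\}.
\]
By the Hahn--Banach theorem, this set contains $D_xS\,h$ whenever $|h|_\alpha\le1$. \qed

\section{Controllability and support}\label{s:control}

\begin{prop}\label{p:support}
Let $\mathcal C\subset\W$ be compact, let $\mathcal O\subset\W$ be open and non-empty, and let $0<t'\le t''$. Then $\bP_t(x,\mathcal O)$ is bounded below by a positive constant for $x\in\mathcal C$ and $t\in[t',t'']$.
\end{prop}

This proposition follows from Lemma \ref{l:control}, which we prove first. We need the following algebraic fact, proved in the appendix.

\begin{lem}\label{l:split}
There are a constant $C$ and spaces $F_0=E_0\subset E_1\subset\cdots$, with $\pi_{2^j/C}H\subset E_j\subset\pi_{C2^j}H$, such that every plane wave $f\in E_j$ can be written as
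\[
f=f^\circ-\frac12\sum_{s=1}^{r}\tB(h_s,h_s').
\]
Here $f^\circ\in F_0$ and $|f^\circ|\le C|f|$. The number of terms satisfies $r\le C$, with $r=0$ if $j=0$. The $h_s,h'_s$ are plane waves in $E_{j-1}$, with norms at most $C2^{Cj}|f|^{1/2}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:control}]
Let $J\ge1$ be the least integer with $E_J\supset\pi_NH$, and put $n=2^J\le CN$. All the explicit fields below have wave numbers at most $CN$, so their Sobolev norms are equivalent up to powers of $N$. Set
\[
U_1=t_N^{-30},\qquad U_{j+1}=U_j^{11/6}.
\]
Let $\Omega_j$ be the least multiple of $\pi/t_N$ that is at least $U_j^{8/3}$. Then $U_j\Omega_j\le2U_{j+1}^2$.

\emph{Step 1: a forest of waves.}
We build one tree for each $i\in I$. A node $p$ at depth $j$ carries a frequency $\omega_p$, a plane wave $f_p\in E_{J-j}$, and the monomial $\Lambda_p=\lambda_i^{2^{J-j}}$. At the root, $\omega_p=0$ and $f_p=b_i/t_N$.

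Given $p$ at depth $j$, use Lemma \ref{l:split} to write
\begin{equation}\label{e:node}
f_p=f_p^\circ-\frac12\sum_{(a,a')}\tB(h_a,h_{a'}).
\end{equation}
Each pair $(a,a')$ gives two children of $p$, which we call \emph{partners}. We set
\[
\omega_a=\nu\,\Omega_{j+1},\qquad\omega_{a'}=\nu\,\Omega_{j+1}+\omega_p,\qquad f_a=\omega_ah_a,\qquad f_{a'}=\omega_{a'}h_{a'} .
\]
Here $\nu$ runs through $1,3,5,\dots$ as $(a,a')$ runs through all the pairs at depth $j+1$ in the forest. Nodes at depth $J$ have no children.

The number of nodes is at most $N^{18}C^J\lesssim1$, so $\nu\lesssim1$. Also $\Omega_{j+1}/\Omega_j\ge U_1$. By induction, every node $a$ at depth $j\ge1$ satisfies
\begin{equation}\label{e:sizes}
\Omega_j\le\omega_a\lesssim\Omega_j,\qquad\omega_a\le\Omega_{j+1}/10,\qquad|h_a|\lesssim U_j .
\end{equation}
The exponent hidden in the last bound is uniform in $j$. Indeed, $|f_p|\le U_1^2$ at the roots. If $|h_p|\le N^{C_1}U_j$, then $|f_p|\le N^{C+C_1}U_{j+1}^2$, and so $|h_a|\le N^{C'+C_1/2}U_{j+1}$ for the children of $p$. It is enough to take $C_1\ge2C'$.

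In particular, each $\omega_a$ at depth $j$ is within $\Omega_j/10$ of an odd multiple of $\Omega_j$. All frequencies are multiples of $\pi/t_N$. For $|\lambda|_\infty<1+\frac1n$ we have $|\Lambda_p|\le3$.

Define
\[
w=\sum_{a\text{ not a root}}\Lambda_a\sin(\omega_at)\,h_a,\qquad g_\lambda=\sum_p\Lambda_p\cos(\omega_pt)\,f_p^\circ,\qquad f=t_N^{-1}\sum_i\lambda_i^nb_i .
\]
Since $\log_2\frac{11}6<0.875$, we have $\log U_J\le CN^{0.875}\log^2N$. Together with $|f_p^\circ|\lesssim U_J\Omega_J$, this proves (1).

\emph{Step 2: an approximate solution.}
Expand $B(w,w)$. The diagonal terms vanish, because each $h_a$ is a plane wave. Two distinct nodes $a,b$ contribute two cosines, with frequencies $\omega_a\pm\omega_b$. By \eqref{e:node}, the difference frequencies of the partners below a node $p$ contribute exactly $\Lambda_p\cos(\omega_pt)(f_p^\circ-f_p)$. Hence
\[
\partial_tw+B(w,w)=g_\lambda-f+R_1,
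\]
where $R_1$ is the sum of the remaining cosines.

A term of $R_1$ that comes from nodes at depths $j\ge j'$ has coefficient $\lesssim U_jU_{j'}$. Its frequency has modulus at least $\Omega_j/2$, by \eqref{e:sizes} and because different pairs have different $\nu$. So $w'=-\int_0^tR_1$ is a sum of sines, with coefficients
\[
\lesssim U_{j'}U_j^{-5/3}\le U_j^{-2/3}.
\]
The field $\widetilde w=w+w'$ vanishes at $t=0$ and at $t=t_N$, and it satisfies
\begin{equation}\label{e:approx}
\partial_t\widetilde w+A\widetilde w+B(\widetilde w,\widetilde w)=g_\lambda-f+R_2,\qquad R_2=A\widetilde w+\tB(w,w')+B(w',w').
\end{equation}

We claim that
\begin{equation}\label{e:small}
[\widetilde w]+[R_2]\lesssim U_1^{-1/15}=t_N^2 .
\end{equation}
There are $\lesssim1$ terms, so we may bound them one at a time. A term of $w$ or $Aw$ at depth $j$ contributes $\lesssim U_j\Omega_j^{-2/5}\le U_j^{-1/15}$. The terms of $w'$, $Aw'$ and $B(w',w')$ have coefficients $\lesssim U_1^{-2/3}$. It remains to treat a term of $\tB(w,w')$. Suppose that it couples a node of $w$ at depth $j''$ with a term of $w'$ from depths $j\ge j'$. Its coefficient is $\lesssim U_{j''}U_{j'}U_j^{-5/3}$, and there are two cases.
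\begin{itemize}
\item If $j''\le j$ and $\min(j',j'')<j$, the coefficient is $\lesssim U_j^{1+6/11-5/3}=U_j^{-4/33}\le U_1^{-1/15}$.
\item Otherwise $j''>j$, or $j=j'=j''$. In both situations the frequency has modulus at least $\Omega_{j''}/2$. In the first this follows from \eqref{e:sizes}, and in the second from the fact that a signed sum of three odd integers is not zero. The coefficient is $\lesssim U_{j''}$, so the term contributes $\lesssim U_{j''}^{-1/15}$.
\end{itemize}
This proves \eqref{e:small}.

\emph{Step 3: the exact solution.}
Let $\zeta=e^{-\cdot A}x+z+\I f$. Since $\partial_t\I f=e^{-tA}f$, we have
\[
\sup_{[0,t_N]}|\zeta|_\alpha\le4R+1,\qquad\|\zeta\|_{t_N}\lesssim t_N^{-1}.
\]
By \eqref{e:approx}, the path $u=\widetilde w+\zeta+v$ solves the controlled equation provided
\[
v=-\I\bigl[B(\zeta+v,\zeta+v)+\tB(\widetilde w,\zeta+v)+R_2\bigr].
\]
By Lemma \ref{l:est} and \eqref{e:small}, on the unit ball of $Y_{t_N}$ the right hand side has norm and Lipschitz constant $\lesssim t_N^{1/8}$. So there is a fixed point with $\|v\|_{t_N}\lesssim t_N^{1/8}$. It is holomorphic in $(x,\lambda)$, being a uniform limit of Picard iterates. Finally $\widetilde w(t_N)=0$ and $|\I f(t_N)-\sum_i\lambda_i^nb_i|_\alpha\lesssim t_N$. This proves (2).
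\end{proof}

\begin{proof}[Proof of Proposition \ref{p:support}]
Fix $R,N_1,\delta>0$, and let $|x|_\alpha\le R$ and $b\in\pi_{N_1}H$ with $|b|_\alpha\le R$. Decompose $b$ into plane waves, and apply Lemma \ref{l:control} with a larger radius and $\lambda=(1,\dots,1)$. For large $N$, the controlled solution ends within $\delta$ of $e^{-t_NA}x+b$ with probability at least $\frac12$. The Cameron--Martin theorem and the Cauchy--Schwarz inequality then give
\begin{equation}\label{e:jump}
\bP_{t_N}\bigl(x,\{x':|x'-e^{-t_NA}x-b|_\alpha\le\delta\}\bigr)\ge\tfrac14\exp\bigl(-\|Q^{-1}g_\lambda\|^2_{L^2H}\bigr)\ge c_N>0,
\end{equation}
uniformly in $x$ and $b$.

The set $\mathcal O$ contains a ball of radius $3\delta$ around some trigonometric polynomial $y$. By continuity of the solution map at zero, there is $\delta'>0$ with the following property: if $|x|_\alpha\le2\delta'$ and $\sup_{[0,t'']}|z|_\alpha\le\delta'$, then $|u(t;x)|_\alpha\le\delta$ for all $t\le t''$. This event for the centred Gaussian process $z$ has positive probability.

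Choose $N_1$ such that $y\in\pi_{N_1}H$ and $|\pi_{N_1}^\perp x|_\alpha\le\delta'$ on $\mathcal C$. Take $N$ large, with $2t_N<t'$. First use \eqref{e:jump}, with $b=-e^{-t_NA}\pi_{N_1}x$ and precision $\delta'$, to reach the ball $|\cdot|_\alpha\le2\delta'$. Then stay in the ball $|\cdot|_\alpha\le\delta$ for a time $t-2t_N$. Then use \eqref{e:jump} with $b=y$ to enter $\mathcal O$. The semigroup property of $\bP$ concludes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{The geometry of modes}

Let $\Pi_k$ be the orthogonal projection onto $k^\perp$. For $a\perp l$, $b\perp m$ and $k=l+m\ne0$,
\begin{equation}\label{e:triad}
\tB(ae^{il\cdot y},be^{im\cdot y})=i\,\Pi_k[(a\cdot m)b+(b\cdot l)a]\,e^{ik\cdot y}.
\end{equation}
Suppose that $a\cdot m\neq0$ and $|l|\ne|m|$. Given $c\perp k$, put
\begin{equation}\label{e:solve}
c'=c+\frac{c\cdot(m-l)}{|l|^2-|m|^2}\,k,\qquad b=\frac1{a\cdot m}\Bigl(c'-\frac{c'\cdot l}{a\cdot m}\,a\Bigr).
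\end{equation}
Since $c'\cdot m=c'\cdot l$, we have $b\perp m$. Also $(a\cdot m)b+(b\cdot l)a=c'$, so the right hand side of \eqref{e:triad} equals $ice^{ik\cdot y}$. If $l$ and $m$ are not parallel we can take $a=\Pi_lm$, and then $a\cdot m\ge|l|^{-2}$.

Let $F_{j+1}=F_0+\operatorname{span}\tB(F_j,F_j)$. These spaces are increasing, finite dimensional and invariant under translations. So each of them is spanned by plane waves. The next lemma is known (see \cite{Ne} in dimension three, after \cite{R04}, and \cite{HM06} in dimension two). We include a short proof.

\begin{lem}\label{l:sat}
Under Assumption \ref{a:Q}, or the assumptions of Theorem \ref{t:2d}, every $H_k$ is contained in some $F_j$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the symmetric set of those $k$ for which the claim holds. By \eqref{e:solve}, if $l,m\in\Gamma$ are not parallel and have different lengths, then $l\pm m\in\Gamma$.

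Such a pair exists in $\K$, unless all the vectors of $\K$ have the same length. In that case we are in dimension three, and we choose independent $l,m,p\in\K$ with $l\cdot m\ge0$ and $(l+m)\cdot p\ge0$. Formula \eqref{e:triad} with $a=\Pi_lm$ and $b=l\times m$ produces the wave $(l\times m)e^{i(l+m)\cdot y}$. Applying \eqref{e:solve} to this wave and to $p$ gives $l+m+p\in\Gamma$. So such a pair always exists in $\Gamma$. Adding repeatedly the shorter vector, with the right sign, to the longer one shows that $\Gamma$ is unbounded.

Let $k\in\Gamma$ with $|k|>3\max_\K|l|$, and let $l\in\K$. Then $k+l\in\Gamma$. This is immediate if $k$ is not parallel to $l$. Otherwise pass through $k+l'$ and $k+l'+l$, where $l'\in\K$ is not parallel to $l$. Since $\K$ generates the lattice, $\Gamma$ is stable under unit steps outside a large cube. So it contains all long vectors. Finally, any $k\ne0$ equals $(k+m)-m$, where $m$ is long, not parallel to $k$, and $|k+m|\neq|m|$.
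\end{proof}

\begin{proof}[Proof of Lemma \ref{l:split}]
Choose $j_0$ with $F_{j_0}\supset\pi_4H$. Put $E_j=F_j$ for $j\le j_0$, and $E_{j_0+i}=F_{j_0}+\pi_{3+2^i}H$ for $i\ge1$. For plane waves in one of the finitely many spaces $F_j$, $j\le j_0$, the decomposition follows from the definition and from linear algebra. In each product we rescale the two factors so that they have the same norm.

Any other plane wave of $E_{j_0+i}$ lies in some $H_k$ with $|k|_\infty\le3+2^i$. There is an integer vector $\delta\equiv k\pmod2$ with $|\delta|_\infty\le3$ that is neither orthogonal nor parallel to $k$. Indeed, a plane and a line cannot cover a $3\times3\times3$ grid, and two lines cannot cover a $3\times3$ grid. The vectors $l=(k+\delta)/2$ and $m=(k-\delta)/2$ are not parallel and have different lengths. They satisfy $|l|_\infty,|m|_\infty\le3+2^{i-1}$.

By \eqref{e:solve}, any wave $ce^{ik\cdot y}$ with $c\perp k$ equals $\tB(\mathbf a,\mathbf b)$, where $\mathbf a$ and $\mathbf b$ are complex waves with wave vectors $l$ and $m$, and $|\mathbf a||\mathbf b|\le C|k|^C|c|$. Its real part is $\tB(\operatorname{Re}\mathbf a,\operatorname{Re}\mathbf b)-\tB(\operatorname{Im}\mathbf a,\operatorname{Im}\mathbf b)$. Rescaling the factors gives the claim, with $f^\circ=0$.
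\end{proof}

\subsection{Proofs of the auxiliary results}

We use the following standard product estimates, valid for every $\alpha\ge\frac34$ and $|s|\le\alpha$:
\begin{equation}\label{e:B}
|B(u,v)|_{\alpha-7/4}\le C|u|_\alpha|v|_\alpha,\qquad|\tB(b,v)|_{s-1}\le C|b|_{\alpha+2}|v|_s .
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:est}]
Write $I_{s,t}$ for the Duhamel integral over $[s,t]$ of the function under consideration. Then
\[
I_{0,t}-I_{0,s}=I_{s,t}+(e^{-(t-s)A}-Id)I_{0,s}.
\]
To bound the norm in $Y_T$ by $CK$, it is therefore enough to prove $|I_{s,t}|_{\alpha-2\beta}\le K(t-s)^\beta$ for $\beta\in\{0,\gamma\}$. Part (a) follows, since $|e^{-tA}B(u,v)|_{\alpha-2\beta}\le Ct^{\beta-7/8}|u|_\alpha|v|_\alpha$.

Part (b) is an estimate of Young type, in the spirit of \cite{GLT}. By \eqref{e:B} it is enough to treat $e^{i\omega t}g(t)$, where
\[
|g(t)|_{\alpha-1}\le1,\qquad|g(t)-g(s)|_{\alpha-1-2\gamma}\le|t-s|^\gamma .
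\]
Let $\delta=\min(1,\pi/|\omega|)$. We have $|e^{-(t-r)A}g(r)|_{\alpha-2\beta}\le C(t-r)^{\beta-1/2}$. So any subinterval of $[s,t]$ of length at most $\delta$ contributes at most $C\delta^{1/2}(t-s)^\beta$ to $I_{s,t}$. This settles the case $t-s\le\delta$.

If $t-s>\delta$, then $e^{i\omega\delta}=-1$. Shifting the integration variable by $\delta$ shows that $2I_{s,t}$ equals two such contributions plus
\[
\int_s^{t-\delta}e^{i\omega r}e^{-(t-r-\delta)A}\bigl[e^{-\delta A}g(r)-g(r+\delta)\bigr]\,dr .
\]
The bracket has norm at most $2\delta^\gamma$ in $V_{\alpha-1-2\gamma}$. So this integral is bounded in $V_{\alpha-2\beta}$ by
\[
C\delta^\gamma\int_0^{t-s}r^{\beta-\gamma-1/2}\,dr\le C\delta^\gamma(t-s)^\beta,
\]
because $\gamma<\frac12$. This proves (b).

For (c), let $(e_k)$ be an orthonormal Fourier basis of $H$. For $\beta\in\{0,\gamma\}$ and small $\theta>0$,
\begin{align*}
\E|z(t)-z(s)|_{\alpha-2\beta}^2&\le C\sum_k|k|^{2\alpha-4\beta}|Q^*e_k|^2\min(|t-s|,|k|^{-2})\\
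&\le C|t-s|^{2\beta+2\theta}\sum_k|k|^{2\alpha-2+4\theta}|Q^*e_k|^2 .
\end{align*}
The last sum is finite because $\alpha$ is admissible. By Kolmogorov's criterion, $\|z\|_T\le T^{\theta/2}Z$, where $Z$ has finite moments of all orders. Finally $\E|z(t)|_1^2\le\varsigma$, and $z$ is Gaussian, so $z\in L^4_{loc}V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ws}]
We adapt \cite[Theorem 5.12]{FR} to the class $L^4V$. The martingales in Definition \ref{d:sol}(2) are the components of a Wiener process $M$ in $H$ with covariance $QQ^*$. Let $u$ be the local solution driven by $M$, and put $v=\xi-u$.

Every bounded stopping time $\tau$ satisfies $\E\,\mathcal E_\tau\le|x|^2$. To see this, approximate $\tau$ from above by stopping times with finitely many non-exceptional values. Then use optional stopping, the weak continuity of $\xi$ in $H$, and Fatou's lemma.

Before $\tau_x$ we have, locally in time, $u\in L^4V$, $B(u,u)\in L^2V_{-1}$ and $B(\xi,\xi)\in L^{4/3}V_{-1}$. So we may apply It\^o's formula to $|\pi_nu|^2$ and $\langle\xi,\pi_nu\rangle$, and let $n\to\infty$. Since $\langle B(\xi,\xi),u\rangle+\langle B(u,u),\xi\rangle=\langle B(v,v),u\rangle$, the result is
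\[
|v(t)|^2+2\int_0^t|v|_1^2\,dr=\mathcal E_t-|x|^2-2\int_0^t\langle\xi,dM\rangle+2\int_0^t\langle B(v,v),u\rangle\,dr .
\]
Moreover
\[
|\langle B(v,v),u\rangle|\le C|v|^{1/2}|v|_1^{3/2}|u|_1\le|v|_1^2+C|u|_1^4|v|^2.
\]

Fix $t$, and let $\theta_s=t\wedge\inf\{r:\int_0^r|u|_1^4\ge s\}$. The function $\varphi(s)=\E|v(\theta_s)|^2$ is bounded, by the energy bounds for $\xi$ and $u$. Take expectations at time $\theta_s$ and change variables in the last integral. This gives $\varphi(s)\le C\int_0^s\varphi$, so $\varphi=0$. On $\{t<\tau_x\}$ we have $\theta_s=t$ for large $s$. Hence $\xi_t=u(t)$ almost surely on this event.
\end{proof}

\end{document}
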